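\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\D}{{\mathscr D}}
\newcommand{\M}{{\mathscr M}}
\newcommand{\K}{{\mathscr K}}
\newcommand{\X}{{\mathscr X}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\DR}{{\rm DR}}
\newcommand{\mult}{{\rm mult}}
\newcommand{\Vt}{\widetilde V}
\newcommand{\alt}{\widetilde\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\bigskip\noindent}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large Semicontinuity and rigidity of spectral Hirzebruch-Milnor classes}
\smallskip
\centerline{\large for hypersurfaces with arbitrary singularities}
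\bigskip\bigskip
{\narrower\small\noindent
{\bf Abstract.} We extend three theorems of Varchenko and Steenbrink from isolated singularities to arbitrary reduced hypersurfaces. From the spectral Hirzebruch-Milnor class of a projective hypersurface we extract integers indexed by the intervals of length one, which count spectral numbers in the isolated case. We prove that they are non-negative, are upper semicontinuous, and satisfy Varchenko's bound. In the resulting $\mu$-constant theorem the Milnor number is replaced by the multiplicity of the discriminant. This multiplicity is constant in a one-parameter family if and only if all the Hodge ideals vary flatly, and the minimal exponent is then constant. We also show that the minimal exponent is constant in any topologically trivial algebraic family of hypersurface germs. Higher du~Bois and higher rational singularities are therefore preserved in both situations.\par}

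\sect{Introduction}
Many applications of the spectrum of an isolated hypersurface singularity rest on three theorems. The number of spectral numbers in a half-open interval of length one is upper semicontinuous \cite{Va2}, \cite{St}. For a hypersurface of degree $d$ in $\PP^n$ this number is bounded by the one for $x_1^d+\cdots+x_n^d$, see \cite{Va2}. Finally the spectrum, and with it the minimal exponent, is constant in $\mu$-constant families \cite{Va1}.

For non-isolated singularities the spectrum is replaced by the {\it spectral Hirzebruch-Milnor class} \cite{MSS}, \cite{MSY}, see \cite{DMO} for local complete intersections. Maxim, Saito, and Yang \cite{MSY} proved in the projective case that its lowest exponent is the {\it minimal exponent} $\alt_X$. It thus detects $k$-du~Bois and $k$-rational singularities, which correspond to $\alt_X\ge k+1$ and $\alt_X>k+1$. Their argument gives a sign to the lowest term only. The degree of the class is not semicontinuous, nor is the Steenbrink spectrum at a point, see 2.5 below. We show that all three theorems nevertheless hold for arbitrary singularities, once the class is paired with a suitable element of $K$-theory.

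Let $Y\subset\PP^N$ be a smooth connected complex projective variety of dimension $n\ge1$. Put $A:=\OO_Y(1)$, and let $X\in|A^d|$ be reduced. We denote by $Y_j$ the intersection of $Y$ with $j$ general hyperplanes, and put $X_{(j)}:=X\cap Y_j$. A number $a\in\Q$ is called {\it regular} if $da\notin\Z$. Let $\Vt$ be the microlocal $V$-filtration on $\OO_Y$ along $X$, and set
$$\Theta_Y(x):=\frac{(1-x)^2}{1-xA}\,\sum_{i=0}^n\,(-x)^i\,[\Omega_Y^{n-i}]\ \in\ K_0(Y)[[x]].\leqno(1)$$
For regular $\ga\in(0,1)$, define integers $\nu_X(k+\ga)$ by
$$\sum_{k\in\Z}\nu_X(k+\ga)\,x^k:=\chi\Bigl(Y,\ \Theta_Y(x)\sum_{k\ge0}\,[\OO_Y/\Vt^{k+\ga}\OO_Y]\,A^{\lceil d(k+\ga)\rceil}x^k\Bigr).\leqno(2)$$
They are linear functions of the spectral Hirzebruch-Milnor class, see Remark~1.2 below.

\hd{Theorem~1.} {\it We have $\nu_X(a)\ge0$ for every regular $a$. If $X$ has only isolated singularities, then $\nu_X(a)$ is the total number of their spectral numbers in $[a-1,a)$. In general}
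$$\alt_X=\inf\{a\mid\nu_{X_{(j)}}(a)>0\ \hbox{\it for some}\ j<n\}.\leqno(3)$$

By a {\it family} we mean a morphism $s\mapsto X_s$ from a smooth connected algebraic curve $S$ to the set of reduced members of $|A^d|$. Its total space is denoted by $\X\subset Y\times S$.

\hd{Theorem~2.} {\it Take a family, a point $0\in S$, and a regular number $a$. Outside a finite subset of $S$ the integer $\nu_{X_s}(a)$ does not depend on $s$, and}
$$\nu_{X_0}(a)\ge\nu_{X_s}(a).\leqno(4)$$

The singular loci of the fibers may have any dimensions here, and $\X$ may be singular.

Assume $d\ge2$. The singular members of $|A^d|$ then form a hypersurface $\Delta$, the {\it discriminant}. If $X$ has isolated singularities, $\mult_X\Delta$ is the sum of their Milnor numbers. In general we have for any regular $\ga$
$$\mult_X\Delta=\sum_{j=0}^{n-1}\,(d-1)^j\sum_{k\in\Z}\nu_{X_{(j)}}(k+\ga).\leqno(5)$$
This one integer controls all the Hodge ideals $I_k(\ga X)$ of \cite{MP1}.

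\hd{Theorem~3.} {\it For a family with $d\ge2$, the following conditions are equivalent.

\noindent{\rm(a)} The multiplicity $\mult_{X_s}\Delta$ is independent of $s$.

\noindent{\rm(b)} For every $j<n$ the function $\nu_{(X_s)_{(j)}}$ is independent of $s$.

\noindent{\rm(c)} The constant sheaf $\Q_{\X}$ has no vanishing cycles relative to $\X\to S$.

\noindent{\rm(d)} For all $k\ge0$ and $\ga\in(0,1]\cap\Q$, the subschemes of $Y$ defined by the $I_k(\ga X_s)$ are the fibers of a closed subscheme of $Y\times S$ which is flat over $S$.

\noindent Under these conditions $\alt_{X_s}$ is constant. In particular, if one fiber has only $k$-du~Bois $($or only $k$-rational\/$)$ singularities, then so does every fiber.}

\medskip
The next theorem needs no projectivity. We write $\alt_{X,y}$ for the minimal exponent at $y$.

\hd{Theorem~4.} {\it Let $Y$ be any smooth variety, $S$ a smooth curve, and $\X\subset Y\times S$ a hypersurface whose fibers $X_s$ are reduced hypersurfaces. Let $B\subset Y$ be open in the classical topology, and $D\subset S$ a disk around $0$. Assume there is a homeomorphism $\Phi$ over $D$ from $B\times D$ onto an open subset of $Y\times D$ with $\Phi^{-1}(\X)=(X_0\cap B)\times D$. Then $\alt_{X_s,\Phi(y,s)}$ is independent of $s\in D$ for every $y\in X_0\cap B$.}

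\medskip
So the log canonical threshold and the $k$-du~Bois and $k$-rational properties are constant in topologically trivial families of possibly non-isolated singularities.

Now let $Y=\PP^n$ with $n,d\ge2$. For an interval $I$, put
$$N_{n,d}(I):=\#\bigl\{b\in\{1,\dots,d-1\}^n\ \big|\ (b_1+\cdots+b_n)/d\in I\bigr\}.$$
Let ${\rm pol}(X)$ be the degree of the gradient map of a defining form of $X$. It is zero exactly when the Hessian determinant vanishes identically.

\hd{Theorem~5.} {\it For a reduced hypersurface $X\subset\PP^n$ of degree $d$ and regular $a$, we have
$$\nu_X(a)\le N_{n,d}\bigl([a-1,a)\bigr).\leqno(6)$$
The differences of the two sides, summed over $a+\Z$, add up to ${\rm pol}(X)$. Moreover, for any half-open interval $I$ of length one, the isolated singular points of $X$ have in total at most $N_{n,d}(I)$ spectral numbers in $I$, whatever the other singularities of $X$ may be.}

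\hd{Corollary~1.} {\it We have ${\rm pol}(X)\ge N_{n,d}\bigl((0,\alt_X)\bigr)$. In particular $\alt_X\le n/d$ if the Hessian vanishes identically.}

\hd{Remark~1.} For arbitrary singularities, semicontinuity was known for the minimal exponent \cite{MP2} and for individual Hodge ideals and higher multiplier ideals \cite{MP1}, \cite{SY}. These results do not give (4), since the ideals enter (2) with alternating signs. Chen and Musta\c t\u a \cite{CM}, answering a question of Laza, proved that the minimal exponent is constant in proper families with a simultaneous log resolution. Theorems~3 and 4 replace that hypothesis by a numerical one and by a topological one.

\hd{Remark~2.} The cyclic coverings used below come from \cite{Va2} and \cite{St}, see also \cite{NS} for the spectrum at infinity. The vanishing of cohomology for a local system with nontrivial monodromy around an ample divisor is classical, see \cite{EV}. We apply it to the vanishing cycles of the family, where it takes the place of the connectivity of the Milnor fiber. The Euler characteristic formula behind (5) is due to Parusi\'nski \cite{Pa}. For isolated singularities, polar degrees were studied through the spectrum by Huh \cite{Hu}.

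\hd{Remark~3.} In the isolated case Varchenko's bound holds also for open intervals. We obtain it only for half-open ones.

\medskip
In Section 1 we identify $\nu_X(a)$ with the defect of a Hodge number. In Section 2 we follow these Hodge numbers in families and prove the theorems.

\sect{1. Spectral classes and Hodge numbers of complements}
In this section we compare the microlocal $V$-filtration with the Hodge ideals in $K_0(Y)$, and use this to compute the Hodge numbers of certain local systems of rank one.

\hd{1.1.~Hodge ideals and microlocal $V$-filtration.} Let $u$ be an invertible function on a smooth variety, and $\ga\in\Q$. The flat bundle $\OO\,u^{-\ga}$, with Hodge type $(0,0)$, is a direct factor of the direct image of the constant variation by the \'etale covering $z^e=u$, where $e\ga\in\Z$. We apply the theory of mixed Hodge modules \cite{Sa1}, \cite{Sa2} to it by taking an eigenspace of the covering group. Our $\D$-modules are left modules unless stated otherwise.

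Let $f$ be a local equation of $X$, and $\ga\in(0,1]\cap\Q$. The Hodge ideals are defined by
$$F_k\bigl(\OO_Y(*X)f^{-\ga}\bigr)=I_k(\ga X)\,f^{-k-\ga},\leqno(1.1.1)$$
where the left-hand side is the Hodge filtration of the open direct image. Let $B_f=\OO_Y[\partial_t]\delta$ be the direct image of $\OO_Y$ by the graph embedding. Put $\sigma=-\partial_tt$, and index the $V$-filtration so that $\sigma+\beta$ is nilpotent on $\Gr_V^\beta$. We identify $B_f[t^{-1}]$ with $\OO_Y(*X)[\sigma]$ by
$$\partial_t^j\delta\ \longmapsto\ (-1)^j\sigma(\sigma-1)\cdots(\sigma-j+1)f^{-j}.$$
Since $\ga>0$, we have $V^\ga B_f=V^\ga(B_f[t^{-1}])$. As a subsheaf of $\OO_Y(*X)[\sigma]$ this is independent of $f$. Indeed, multiplying $f$ by a unit amounts to multiplying the coordinate $t$ by that unit, which preserves $V$ and $\sigma$. Let $E_k$ be its subsheaf of elements of degree at most $k$ in $\sigma$. We use the following facts from \cite{Sa3} and \cite{MP2}.

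\smallskip\noindent
(i) The coefficient of $\sigma^k$ gives an isomorphism $E_k/E_{k-1}\cong\Vt^{k+\ga}\OO_Y\otimes\OO_Y(kX)$.

\noindent
(ii) The evaluation at $\sigma=-\ga$ maps $E_k$ onto $I_k(\ga X)\otimes\OO_Y(kX)$.

\noindent
(iii) Each of $I_k(\ga X)$ and $\Vt^{k+\ga}\OO_Y$ is the unit ideal at $y$ if and only if $k+\ga\le\alt_{X,y}$.

\hd{Proposition~1.1.} {\it We have $[I_k(\ga X)]=[\Vt^{k+\ga}\OO_Y]$ in $K_0(Y)$.}

\medskip\noindent{\it Proof.} An element of the kernel in (ii) has the form $(\sigma+\ga)w$, where $w\in\OO_Y(*X)[\sigma]$ has degree at most $k-1$. As $\sigma+\ga$ is invertible on $\Gr_V^\beta$ for $\beta<\ga$, we get $w\in E_{k-1}$. Hence the sequence
$$0\to E_{k-1}\xrightarrow{\ \sigma+\ga\ }E_k\to I_k(\ga X)\otimes\OO_Y(kX)\to0$$
is exact (compare \cite{DY}). The assertion follows from this and (i).

\hd{1.2.~Hodge numbers of the complement.} Let $\ga\in(0,1)$ be regular, and let $f\in\Gamma(Y,A^d)$ define $X$. Take a general linear form $h$, with zero locus $H\subset Y$. On $U_X:=Y\setminus(X\cup H)$, let $\K$ be the local system corresponding to $\OO\,(f/h^d)^{-\ga}$. Put
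$$h_X(k+\ga):=\dim\Gr_F^{n-k}H^n(U_X,\K)=\dim\Gr_F^kH_c^n(U_X,\K^\vee).\leqno(1.2.1)$$
The cohomology in the other degrees vanishes by Proposition~1.3 below, applied to a constant family.

\hd{Proposition~1.2.} {\it If $X'\in|A^d|$ is smooth, then for every regular $a$}
$$\nu_X(a)=h_{X'}(a)-h_X(a).\leqno(1.2.2)$$

\noindent{\it Proof.} Let $(\M,F)$ be the filtered $\D_Y$-module underlying the open direct image of $\K$. After a local trivialization of $A$ we have $\M=\M'\otimes_{\OO_Y}\M''$ with
$$\M'=\OO_Y(*X)f^{-\ga},\qquad\M''=\OO_Y(*H)h^{d\ga},\qquad F_i\M''=\OO_Y\bigl((\lceil d\ga\rceil+i)H\bigr)h^{d\ga}\quad(i\ge0).$$
Since $H$ is general, the characteristic varieties of $\M'$ and $\M''$ meet only in the zero section. So $\M$ is a non-characteristic restriction of $\M'\boxtimes\M''$, and $F$ is the tensor product filtration, see \cite[2.25]{Sa2}. Moreover $h$ is a non-zero-divisor on $\Gr^F\M'$, as this coherent sheaf on $T^*Y$ has finitely many associated points. Using (1.1.1) we get in $K_0(Y)[[x]]$
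$$\sum_k\,[\Gr_k^F\M]\,x^k=\Bigl((1-x)\sum_{k\ge0}\,[I_k(\ga X)]A^{dk}x^k\Bigr)\cdot\frac{(1-x)A^{\lceil d\ga\rceil}}{1-xA}.$$
The strictness of the direct image to a point gives
$$h_X(k+\ga)=\sum_i\,(-1)^i\chi\bigl(Y,\Omega_Y^{n-i}\otimes\Gr^F_{k-i}\M\bigr).$$
Therefore
$$\sum_kh_X(k+\ga)\,x^k=\chi\Bigl(Y,\ \Theta_Y(x)\sum_{k\ge0}\,[I_k(\ga X)]\,A^{\lceil d(k+\ga)\rceil}x^k\Bigr).\leqno(1.2.3)$$
All the Hodge ideals of $\ga X'$ are trivial. We subtract, and apply Proposition~1.1. This proves Proposition~1.2.

\medskip
Summing (1.2.2) over $a+\Z$, we see that
$$\mu(X):=\sum_k\nu_X(k+\ga)=(-1)^n\bigl(\chi(U_{X'})-\chi(U_X)\bigr)\leqno(1.2.4)$$
is independent of $\ga$. A general $Y_j$ is non-characteristic for $\M'$. So $I_k(\ga X_{(j)})$ is the restriction of $I_k(\ga X)$, with no higher Tor. By the conormal sequence and the Koszul resolution of $\OO_{Y_j}$, we get
$$\sum_k\nu_{X_{(j)}}(k+\ga)\,x^k=\chi\Bigl(Y,\ \Theta_Y(x)\Bigl(\frac{A-1}{1-xA}\Bigr)^{j}\sum_{k\ge0}\,[\OO_Y/I_k(\ga X)]\,A^{\lceil d(k+\ga)\rceil}x^k\Bigr).\leqno(1.2.5)$$

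\hd{Remark~1.2.} With $L=A^d$, the sum over $k$ on the right-hand side of (2) equals
$$\frac{A^{\lceil d\ga\rceil}}{1-xL}\ \sum_\beta\,[\Gr_{\Vt}^\beta\OO_Y]\,(xL)^{\lfloor\beta-\ga\rfloor+1}.$$
Fix $\beta$ modulo $\Z$. Up to a fixed twist, the sheaves $\Gr_{\Vt}^{\beta+p}\OO_Y\otimes L^p$ are the Hodge graded pieces of one eigenspace of the vanishing cycle module, see \cite[1.2--1.3]{MSY}. Multiplication by $\sum_i(-x)^i[\Omega_Y^{n-i}]$ turns them into the graded de Rham complexes, whose Todd classes make up the spectral Hirzebruch-Milnor class. The Riemann-Roch theorem thus expresses $\nu_X(a)$ linearly in terms of this class. By Proposition~1.1 the image of the class in the homology of $Y$ is determined by the Hodge ideals.

\hd{1.3.~A vanishing theorem in families.} Take a family and a point $0\in S$. After shrinking $S$, we may assume that $s$ is a local coordinate vanishing only at $0$, and that $\X$ is defined by $F\in\Gamma(Y,A^d)\otimes\Gamma(S,\OO_S)$. Define $\K$ on the complement of $\X\cup(H\times S)$ using $(F/h^d)^{-\ga}$. Let $P$ be the extension by zero of $\K^\vee[n]$ to $Y\times S$, and $P_0$ its restriction to $Y\times\{0\}$.

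The open embeddings involved are affine, so $P[1]$ and $P_0$ are perverse \cite{BBD}. Hence the (unshifted) nearby and vanishing cycles of $P$ are perverse, and we have a short exact sequence
$$0\to P_0\to\psi_sP\to\varphi_sP\to0\leqno(1.3.1)$$
underlying one of mixed Hodge modules.

\hd{Proposition~1.3.} {\it Let $\ga$ be regular, and $h$ general. If $Q$ is one of the three terms of {\rm(1.3.1)}, then $H^i(Y,Q)=0$ for $i\ne0$.}

\medskip\noindent{\it Proof.} Let $j:Y\setminus H\to Y$ be the inclusion. It is enough to show that
$$j_!j^*Q=Q={\bf R}j_*j^*Q.\leqno(1.3.2)$$
Indeed, $Y\setminus H$ is affine, so the two forms of Artin's vanishing theorem \cite[4.1]{BBD} then apply.

Let $W$ be the vector space of linear forms. Construct a complex ${\bf P}$ on $Y\times S\times W$ in the same way as $P$, using the universal linear form ${\bf h}(y,w)=w(y)$. Trivialize $A$ locally. For each $y$, the function ${\bf h}(y,\cdot)$ is a nonzero linear form on $W$. So we can locally identify $Y\times S\times W$ with $Y\times S\times\C\times\C^{N}$ over $Y\times S$ in such a way that ${\bf h}$ is the coordinate of $\C$.

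In these coordinates ${\bf P}$ is the external product of a complex on $Y\times S$, the extension by zero of a rank one local system on $\C^*$, and a constant sheaf. The monodromy of the local system is $e^{\pm2\pi id\ga}\ne1$. Its extension by zero therefore coincides with its derived direct image. The restriction to $s=0$ and the functors $\psi_s$, $\varphi_s$ act on the first factor only. So the analogue of (1.3.2) holds on $Y\times W$ along $\{{\bf h}=0\}$.

The fiber over a general $h\in W$ is transversal to a Whitney stratification adapted to ${\bf P}$ and to $\{s=0\}$. The restriction to it commutes with $\psi_s$, $\varphi_s$, and ${\bf R}j_*$, see \cite[Section 4.3]{Sch}. We get (1.3.2), and Proposition~1.3 follows.

\sect{2. Proofs of the main theorems}
In this section we deduce the inequalities from Proposition~1.3, and then study the case of equality. We finish with an example.

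\hd{2.1.~Proofs of Theorems~1 and 2.} Let $a=k+\ga$ with $\ga\in(0,1)$ regular. By Proposition~1.3 we have an exact sequence of mixed Hodge structures
$$0\to H_c^n(U_{X_0},\K^\vee)\to H^0(Y,\psi_sP)\to H^0(Y,\varphi_sP)\to0.$$
A general $h$ is general for $X_0$ and for all but finitely many $X_s$. Over a dense open subset of $S$, the groups $H^n_c(U_{X_s},\K^\vee)$ form an admissible variation of mixed Hodge structure. Nearby cycles commute with projective direct images \cite[2.14]{Sa2}. So the middle term is the limit of this variation, and its $\Gr_F^k$ has dimension $h_{X_s}(a)$. By Proposition~1.2 we obtain for general $s$
$$\nu_{X_0}(a)-\nu_{X_s}(a)=\dim\Gr_F^kH^0(Y,\varphi_sP)\ge0.\leqno(2.1.1)$$
This proves Theorem~2. Joining $X$ to a smooth member by a pencil, we get $\nu_X(a)\ge0$.

Let $y$ be an isolated singular point with spectral numbers $\beta_1,\dots,\beta_\mu\in(0,n)$. Near $y$ the vanishing cycle module is supported at $y$. Its graded module is then free over $\C[\partial_1,\dots,\partial_n]$, with generators given by the graded Jacobian ring, see \cite{JKSY}. Thus
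$$\sum_\beta\dim\Gr_{\Vt}^\beta\OO_{Y,y}\ t^\beta=(1-t)^{-n}\sum_it^{\beta_i},$$
and hence
$$\sum_{k\ge0}\dim\bigl(\OO_{Y,y}/\Vt^{k+\ga}\OO_{Y,y}\bigr)\,x^k=(1-x)^{-n-1}\sum_ix^{\lfloor\beta_i-\ga\rfloor+1}.$$
The virtual rank of $\Theta_Y(x)$ is $(1-x)^{n+1}$. So the contribution of $y$ to $\nu_X(a)$ is the number of $i$ with $a-1\le\beta_i<a$.

It remains to show (3). If $a\le\alt_X$, all the $\nu_{X_{(j)}}(a)$ vanish by (1.2.5) and 1.1\,(iii). Assume $\alt_X<a<\alt_X+1$. Then $I_i(\ga X)$ is trivial for $i<k$, and is nontrivial for $i=k$. Let $j$ be the dimension of the support of $\OO_Y/I_k(\ga X)$. By (1.2.5), $\nu_{X_{(j)}}(a)$ is the length of the restriction of this sheaf to $Y_j$, which is positive. This proves Theorem~1.

\hd{2.2.~Proof of Theorem~3.} We start with a local statement, for $Y$, $S$, $\X$ as in the first sentence of Theorem~4.

\hd{Proposition~2.2.} {\it Assume $\varphi_s\Q_{\X}=0$ near a point $w\in X_0$. For all $k\ge0$ and $\ga\in(0,1]\cap\Q$, the sheaf $\OO_{Y\times S}/I_k(\ga\X)$ is flat over $S$ at $w$, and $I_k(\ga\X)\,\OO_{Y\times\{0\}}=I_k(\ga X_0)$ at $w$.}

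\medskip\noindent{\it Proof.} Let $F$ be a local equation of $\X$, and $j$ the inclusion of its complement. The hypothesis gives $\varphi_sj_!\C=0$. Let $\K$ be any rank one local system on the complement. The stalkwise Euler characteristic of $\varphi_sj_!\K$ depends only on that of $j_!\K$, so it is identically zero. Since $\varphi_sj_!\K[n]$ is perverse, it vanishes. By duality the module $\M:=\OO_{Y\times S}(*\X)F^{-\ga}$ has no vanishing cycles along $s=0$.

For the $V$-filtration along $s=0$, this means that $\Gr_V^\beta\M=0$ unless $\beta$ is a positive integer. Hence $\M=V^1\M$ and $V^2\M=s\M$. For a mixed Hodge module, $s:F_kV^1\M\to F_kV^2\M$ is bijective \cite[3.2.1]{Sa1}. Thus
$$F_k\M\cap s\M=sF_k\M.$$
By (1.1.1), $s$ is a non-zero-divisor on $\OO_{Y\times S}/I_k(\ga\X)$. This is the flatness.

The quotient $\M/s\M$ with the induced filtration underlies the nearby cycles. As the vanishing cycles are zero, these coincide with the $!$-pullback to $s=0$, up to a shift and a Tate twist. This pullback commutes with open direct images. So the induced filtration on $\M/s\M=\OO_Y(*X_0)(F|_{s=0})^{-\ga}$ is the Hodge filtration, the indexing being checked outside $X_0$. Proposition~2.2 follows.

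\medskip
We next prove (5). The embedding of $Y$ by $A^d$ contains no line. By projective duality, $\Delta$ is a hypersurface whose general point corresponds to a member with exactly one node. Let $G\in|A^d|$ be general. Apart from $X$, the pencil spanned by $X$ and $G$ has $\deg\Delta-\mult_X\Delta$ singular members, each with one node. Its members other than $G$ all have the same intersection with $G$, and a node changes the Euler characteristic by $(-1)^n$. Integrating over the parameter space $\C^*$, we get
$$(-1)^n\chi\bigl(Y\setminus(X\cup G)\bigr)=\deg\Delta-\mult_X\Delta.\leqno(2.2.1)$$
Let $c$ be the Chern-Schwartz-MacPherson class of $Y\setminus X$, and $\eta=c_1(A)$. The formula for general hypersurface sections (see \cite{Al}) gives
$$\chi\bigl(Y\setminus(X\cup G)\bigr)=\int\frac{c}{1+d\eta},\qquad\chi\bigl(Y_j\setminus(X\cup Y_{j+1})\bigr)=\int\frac{\eta^j\,c}{(1+\eta)^{j+1}}.$$
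Since $(1+d\eta)^{-1}=\sum_j(1-d)^j\eta^j(1+\eta)^{-j-1}$, the left-hand side of (2.2.1) equals
$$\sum_{j=0}^n\,(d-1)^j(-1)^{n-j}\chi\bigl(Y_j\setminus(X\cup Y_{j+1})\bigr).$$
Subtract this from the same expression for a smooth $X'$. The terms with $j=n$ cancel, and (1.2.4) gives (5).

\smallskip
(a)$\,\Leftrightarrow\,$(b). Fix $0\in S$, and choose $Y_j$ general for $X_0$ and for general $X_s$. By Theorem~2 applied in $Y_j$, each term of (5) is at least as large at $0$ as at a general point. The coefficients $(d-1)^j$ are positive. So the sum takes the same value at these two points if and only if each term does.

(b)$\,\Rightarrow\,$(c). By (1.2.4) the numbers $\chi(X_s\cap Y_j)$ are independent of $s$, for every $j$. Put $Q:=\varphi_s\Q_{\X}[n-1]$ at a point $0\in S$. This is perverse, since $\X$ is a hypersurface in a smooth variety. Vanishing cycles commute with the restriction to a general $Y_j$ and with proper direct images. So for general $s$
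$$\chi(Y_j,Q|_{Y_j})=\pm\bigl(\chi(X_s\cap Y_j)-\chi(X_0\cap Y_j)\bigr)=0.$$
Assume $Q\ne0$, and let $j$ be the dimension of its support. Then $Q|_{Y_j}$ is nonzero, has finite support, and lies in a single degree. Its Euler characteristic is not zero, a contradiction.

(c)$\,\Rightarrow\,$(d). This is Proposition~2.2.

(d)$\,\Rightarrow\,$(b). The right-hand side of (1.2.5) is constant in a flat projective family.

\smallskip
Finally, the fibers of a flat projective family over $S$ are all empty or all non-empty. So (d) and 1.1\,(iii) imply that $\alt_{X_s}$ is constant. This proves Theorem~3.

\hd{2.3.~Proof of Theorem~4.} We need to read off the minimal exponent from the stalks of the vanishing cycles. The following lemma is presumably known to experts.

\hd{Lemma~2.3.} {\it Let $M$ be a bounded complex of mixed Hodge modules on a smooth variety, and $k\in\Z$. Let $Z$ be the union of the supports of the $\Gr_F^p\DR(M)$ with $p\le k$. Let $T$ be the set of points $w$ such that $\Gr_F^pH^{\bullet}(M_w)\ne0$ for some $p\le k$. Then $Z$ is the closure of $T$.}

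\medskip\noindent{\it Proof.} Say that $M$ is {\it $k$-trivial} if $Z=\emptyset$. This property is stable under cones. The functor $\Gr_F\DR$ is compatible with duality \cite[2.4]{Sa1}. So $M$ is $k$-trivial if and only if $F_k=0$ on the right $\D$-modules underlying the cohomology of its dual.

The latter condition is preserved by $j_*$ for an open embedding $j$. For the complement of a principal divisor this follows from the formula $F_pj_*N=\sum_{i\ge0}(V_0\cap j_*F_{p-i}N)\,\partial_t^i$ on the graph, see \cite[3.2.3]{Sa1} and \cite[2.8]{Sa2}. The general case follows using a \v Cech complex. So $k$-triviality is preserved by $j_!$. By the triangle $j_!j^*\to{\rm id}\to i_*i^*$, it is also preserved by $i_*i^*$ for a closed embedding $i$. Taking for $i$ the inclusion of a point, we get $T\subset Z$.

Conversely, we may remove the closure of $T$ and assume $T=\emptyset$. Then $M$ is a successive extension of shifted extensions by zero of variations on smooth strata, and these variations have $\Gr_F^p=0$ for $p\le k$. Each of them is $k$-trivial, hence so is $M$. This proves Lemma~2.3.

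\medskip
Theorem~4 is local along the sets $\Phi(\{y\}\times D)$, which we call {\it trajectories}. So we may assume that $\X$ has an equation $F$. Let $M^\lambda$ be the $\lambda$-eigenspace of $\varphi_F\C_{Y\times S}$ for the semisimple part of the monodromy, and write $\lambda=e^{2\pi i\ell(\lambda)}$ with $\ell(\lambda)\in[0,1)$. By \cite[2.1]{MSY}, we have $\alt_{\X,w}>a$ if and only if $\Gr_F^p\DR(M^\lambda)=0$ near $w$ whenever $p+\ell(\lambda)\le a$. By Lemma~2.3, the set $\{w\mid\alt_{\X,w}\le a\}$ is the closure of the constructible set
$$T_a:=\{w\mid\Gr_F^pH^{\bullet}(M_w^\lambda)\ne0\ \hbox{for some $p,\lambda$ with}\ p+\ell(\lambda)\le a\}.$$

We show that $T_a$ meets the image of $\Phi$ in a union of trajectories. The nearby cycles of $F$ are defined by an infinite cyclic covering of the complement of $\X$. Via $\Phi$ this complement is $(B\setminus X_0)\times D$, so the covering is pulled back from $B\setminus X_0$. Hence the cohomology sheaves of $M^\lambda$ are locally constant on each trajectory.

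Choose an algebraic Whitney stratification with connected strata on which these sheaves are variations of mixed Hodge structure. Take a point $w$ and a sufficiently small ball $B_w$ around it. For $w'$ close to $w$ on the same trajectory, the morphism
$$H^{\bullet}(M^\lambda_w)=H^{\bullet}(B_w,M^\lambda)\to H^{\bullet}(M^\lambda_{w'})\leqno(2.3.1)$$
is bijective. Intersect the stratum of $w'$ with $B_w$, and let $\Sigma$ be the connected component containing $w'$. Then (2.3.1) remains bijective when $w'$ is replaced by any point of $\Sigma$.

The set $\Sigma$ determines a point above $w$ in the normalization of the closure of the stratum. A general curve through this point gives a morphism from a smooth pointed algebraic curve, which sends the base point to $w$ and a punctured neighborhood of it into $\Sigma$. The pullback of $M^\lambda$ to this curve has no vanishing cycles at the base point. So $H^{\bullet}(M^\lambda_w)$ is isomorphic to the limit mixed Hodge structure, and the dimensions of its $\Gr_F^p$ are those at $w'$. These dimensions are thus locally constant on the trajectories, as claimed.

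The closure of $T_a$ has the same property. So $\alt_{\X,w}$ is constant on each trajectory. On the other hand, the existence of $\Phi$ shows that $\Q_{\X}$ has no vanishing cycles relative to $S$ on the image of $\Phi$. By Proposition~2.2 and 1.1\,(iii), we have $\alt_{\X,w}=\alt_{X_s,w}$ for $w\in X_s$ there. This proves Theorem~4.

\hd{2.4.~Proofs of Theorem~5 and Corollary~1.} Dimca and Papadima \cite[Theorem 1]{DP} proved that ${\rm pol}(X)=(-1)^n\chi(U_X)$. So
$$\sum_kh_X(k+\ga)={\rm pol}(X).\leqno(2.4.1)$$
The cone $C=\{x_1^d+\cdots+x_n^d=0\}\subset\PP^n$ has polar degree zero, hence $h_C=0$. Its only singular point has the spectral numbers $(b_1+\cdots+b_n)/d$. By Theorem~1 and Proposition~1.2 we get $h_{X'}(a)=N_{n,d}([a-1,a))$ for smooth $X'$. Therefore
$$\nu_X(a)+h_X(a)=N_{n,d}\bigl([a-1,a)\bigr).\leqno(2.4.2)$$
This gives the first two assertions of Theorem~5.

For the last one, we may move $I$ slightly and assume $I=[a-1,a)$ with $a=k+\ga$ regular. Consider the family $f+sg$, where $g$ defines a smooth hypersurface containing no isolated singular point of $X$. Near a point of $Y\times\{0\}$ outside ${\rm Sing}\,X$, the divisor $\X\cup(H\times S)$ has normal crossings relative to $S$. So $\varphi_sP$ is supported on ${\rm Sing}\,X$. Its stalk at an isolated singular point $y$ is then a direct factor of $H^0(Y,\varphi_sP)$. Let $c_y$ be the dimension of $\Gr_F^k$ of this stalk. By (2.1.1) we have
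$$\sum_yc_y\le\nu_X(a),\leqno(2.4.3)$$
with equality if all the singularities are isolated.

It remains to identify $c_y$. It depends only on $a$ and on the germ of $f/g$ at $y$ in the \'etale topology. By finite determinacy and Artin approximation, it depends only on a sufficiently high jet of $f/g$. Take $d'\gg0$ with $d'a\notin\Z$, and a smooth form $g'$ of degree $d'$ with $g'(y)\ne0$. Let $f'$ be general among the forms of degree $d'$ such that $f'/g'$ has this jet at $y$. By Bertini's theorem, $y$ is the only singular point of $\{f'=0\}$. The case of equality in (2.4.3) and Theorem~1 show that $c_y$ is the number of spectral numbers of $(X,y)$ in $I$. Theorem~5 now follows from (2.4.3) and (6).

For Corollary~1, choose a regular $a\le\alt_X$ with $N_{n,d}([a,\alt_X))=0$. Then $\nu_X(a-i)=0$ for all integers $i\ge0$. Summing (2.4.2) over these values and using (2.4.1), we get the inequality. The last assertion holds because the smallest exponent counted by $N_{n,d}$ is $n/d$.

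\hd{2.5.~An example.} Let $X_s=\{x_1x_2+sx_3^2=0\}\subset\PP^3$. The degree of the Milnor class is $(-1)^3(\chi(X_s)-\chi(X'))$ with $X'$ a smooth quadric. It equals $1$ for $s\ne0$ and $0$ for $s=0$, so it is not upper semicontinuous. Nor is the Steenbrink spectrum at the vertex. It is $t^{3/2}$ for $s\ne0$, while at $s=0$ it has a single integral exponent, with coefficient $-1$.

We now compute (2) for $X_0$. On $\PP^n$ the Euler sequence gives
$$\Theta_{\PP^n}(x)=(1-x)(1-xA)^nA^{-n-1}.$$
We have $I_k(\ga X_0)=(x_1,x_2)^k$. For $k=1,2$, the quotients have Hilbert polynomials $p_1(m)=m+1$ and $p_2(m)=3m+1$. With $m=\lceil2a\rceil-4$ we get
$$\nu_{X_0}(a)=\begin{cases}p_1(m)=m+1&(1<a<2),\\ p_2(m)-3p_1(m-1)-p_1(m-2)=2-m&(2<a<3).\end{cases}$$
Thus $\nu_{X_0}(a)=1$ for regular $a\in(3/2,5/2)$, and it vanishes elsewhere by Theorems~1 and 5. So $\nu_{X_0}=\nu_{X_s}$, and the double line counts as one spectral number $3/2$. Both (4) and (6) are equalities here. The minimal exponent $\alt_{X_0}=1$ appears in the hyperplane section, as (3) predicts, and (5) gives $\mult_{X_0}\Delta=2$, the corank of the quadric.

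\end{document}
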